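\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bal}{Bal}
\theoremstyle{definition}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{Typical coaffine convex cores are polyhedral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the coaffine deformations in $\SL(4,\R)$ of a Hitchin representation $\rho:\pi_1S\to\SL(3,\R)$. For every non-Fuchsian $\rho$, we prove that an open and dense set of deformations, of full Lebesgue measure, have convex cores bounded by finitely many ideal triangles, with purely atomic bending measures. This answers a question of Bobb and Farre. The main ingredient is an a priori bound for the splitting sequence of almost every affine lamination with prescribed holonomy, in every genus.
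\end{abstract}

\section{Introduction}

In this paper we determine the shape of the convex core of a typical coaffine surface group.

Let $S$ be a closed oriented surface of genus $g\ge2$, and let $\rho:\pi_1S\to\SL(3,\R)$ be Hitchin. Up to conjugation by cotranslations, the coaffine representations
\[\eta_Z=\begin{pmatrix}\rho&0\\ Z&1\end{pmatrix}\]
are parameterized by $H_\rho=H^1(\pi_1S,(\R^3)^*_\rho)\cong\R^{6g-6}$. Each acts convex cocompactly on $\RP^3$. Bobb and Farre \cite{BF} showed that the top of the convex core is bent along a geodesic lamination $\lambda(Z)$ carrying an \emph{affine} transverse measure, and that this measure determines $Z$.

They ask what these bending data typically look like \cite[\S1.4]{BF}. They expect purely atomic measures to be topologically generic, and leave open whether such measures have full Lebesgue measure. We settle both points for every $\rho$.

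\subsection{Main results}

A \emph{spun triangulation} is a maximal geodesic lamination with finitely many leaves. It consists of a multicurve and $6g-6$ isolated leaves spiraling onto it, and it cuts $S$ into $4g-4$ ideal triangles. Call it \emph{$\rho$-contracting} if no closed leaf has middle eigenvalue $1$, and every isolated leaf spirals in the direction in which parallel transport contracts transverse mass.

By a construction of Ungemach (see \cite[\S1.2]{BF}), any positive masses on the isolated leaves of a $\rho$-contracting spun triangulation $\lambda$ form a bending measure. Thus
\[\Delta(\lambda)=\{Z\in H_\rho:\lambda(Z)=\lambda\}\]
is an open simplicial cone.

\begin{maintheorem}\label{main}
For a Hitchin representation $\rho:\pi_1S\to\SL(3,\R)$, the following are equivalent.
\begin{enumerate}
\item $\rho$ is not Fuchsian.
\item For almost every $Z\in H_\rho$, the bending measure is purely atomic.
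\item The union of the cones $\Delta(\lambda)$, over all $\rho$-contracting spun triangulations, is open, dense, and of full measure in $H_\rho$.
\end{enumerate}
\end{maintheorem}

Replacing $Z$ by $-Z$ exchanges the top and the bottom of the convex core. So, however close a non-Fuchsian $\rho$ is to the Fuchsian locus, both boundary components are typically polyhedral. The Bobb--Farre sphere $\mathcal{PML}^\rho(S)$ is tiled by disjoint open simplices, up to a closed null set.

Behind this lies a statement in one-dimensional dynamics. The terminology is explained in \S\ref{sec:prelim}.

\begin{maintheorem}\label{maintrack}
Let $\tau$ be a generic snug train track for a maximal geodesic lamination. Fix a flat oriented line bundle over $\tau$ with non-trivial holonomy around at least one complementary trigon. Then almost every positive affine weight on $\tau$ is an atomic measure on a spun triangulation.
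\end{maintheorem}

Two further difficulties separate Main Theorem \ref{maintrack} from Main Theorem \ref{main}. The flat bundle of a bending measure depends on the unknown lamination. Moreover, its holonomy might be trivial around every trigon even when $\rho$ is not Fuchsian.

\subsection{Context}

Affine laminations were studied by Hatcher and Oertel \cite{HO}. Liousse \cite{Li} proved that Morse--Smale dynamics is topologically generic among transversely affine foliations. Ghazouani conjectured that it is also generic in measure \cite{Gh2}, and proved this for dilation tori with two singularities \cite{Gh1}. See \cite{BFG,HW} for other families of low complexity, and \cite{BGT} for the existence of closed leaves in general. Main Theorem \ref{maintrack} is a counterpart of that conjecture for maximal, hence non-orientable, laminations, with the holonomy held fixed.

The a priori bounds of Ghazouani and Ulcigrai \cite{GU} concern almost every \emph{combinatorial rotation number}. Ours concern almost every \emph{parameter}, and the two measures need not be related.

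Several ideas are borrowed. Trapping typical laminations in open sets with closed leaves recalls the theorem of Danthony and Nogueira on non-orientable surfaces \cite{DN}. Lemma \ref{lem:jump} is in the tradition of \cite{Bos,KMS}. Playing the polynomial count of Birman and Series \cite{BS} against exponential estimates is familiar from \cite{Th}. Sums over gaps and slithering come from \cite{Bon,BD,BF}. Lemma \ref{lem:rigid} uses Dehn twists and total positivity in the manner of Bridgeman, Canary, and Labourie \cite{BCL}.

\subsection{Questions}

Is the convex core also polyhedral for almost every convex cocompact surface group in $\SL(4,\R)$? Our argument uses linearity in $Z$ and does not decide this. We would also like to know the Hausdorff dimension of the complement of $\bigcup\Delta(\lambda)$.

\subsection{Outline of the paper}

Section \ref{sec:prelim} sets up affine weights and their splitting sequences. Section \ref{sec:coord} builds linear coordinates on $H_\rho$ from a maximal lamination. Section \ref{sec:bounds} proves the a priori bounds, and Section \ref{sec:holes} deduces Main Theorem \ref{maintrack}. Section \ref{sec:rigid} treats trivial holonomy, and is where the non-Fuchsian hypothesis enters. Main Theorem \ref{main} is proved in Section \ref{sec:proof}.

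\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to line. We use \cite{PH} for standard facts on train tracks.

\subsection{Bending data}

Let $\Omega\subset\RP^2$ be the strictly convex $C^1$ domain divided by $\rho$. The \emph{pole} of a chord $\ell$ of $\Omega$ is the intersection of the tangent lines at its endpoints. For a co-oriented chord, $e_\ell$ denotes a covector vanishing on $\ell$ and positive on its positive side. The vector $v_\ell$ representing the pole is normalized by $e_\ell(v_\ell)=1$.

We write $h_\rho(\gamma)$ for the logarithm of the middle eigenvalue of $\rho(\gamma)$, and extend $h_\rho$ additively to oriented multicurves.

\begin{theorem}[{\cite[\S\S3--5]{BF}}]\label{thm:BF}
The limit curve of $\eta_Z$ is the graph of a H\"older function $\phi_Z$, defined and linear on each line of $\R^3$ over $\partial\Omega$. Over each component $P$ of $\Omega\setminus\widetilde{\lambda(Z)}$, the top of the convex hull is the graph of a covector $\alpha_P$. There is a positive measure $\mu$, with support $\lambda(Z)$ and with $e_\ell\,d\mu$ equivariant, such that
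\[\alpha_P-\alpha_Q=\int e_\ell\,d\mu(\ell).\]
The integral is over the leaves separating $P$ from $Q$, co-oriented toward $Q$. Integration is a bijection from non-zero equivariant measures on geodesic laminations to $H_\rho\setminus\{0\}$.
\end{theorem}

Equivariance determines $\phi_Z$ at attracting fixed points. Hence $\phi_Z$ is linear in the cocycle $Z$, and it is the restriction of a covector exactly when $Z$ is a coboundary.

\subsection{Train tracks and affine weights}

Let $\tau$ be a generic (trivalent) track obtained by collapsing the horocyclic ties of a thin neighborhood of a maximal geodesic lamination; this is what we mean by a \emph{generic snug} track. It has $4g-4$ complementary trigons, $m=12g-12$ switches, and $3m/2$ branches. Each switch has one large half-branch, two small ones, and one cusp. We number the cusps and identify them with the switches.

The hyperbolic lengths of the branches satisfy the strict triangle inequalities in each trigon. Two geodesics following the same train path for $j$ branches on both sides of a tie are $O(e^{-cj})$-close there.

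Take a flat oriented line bundle over $\tau$ and a positive frame over each branch. The switch conditions then read $w_b=\chi'w_{b'}+\chi''w_{b''}$, with $\chi',\chi''>0$. We call the list $\chi$ of these coefficients the \emph{gains}, and write $\hol_\chi\in H^1(\tau,\R)$ for the logarithm of the holonomy. Gains on $\tau$ always range over a compact set, and our constants are uniform on that set.

Let $W_\chi$ be the space of real solutions, or \emph{weights}, with its Euclidean volume and unit ball $B$. The signs in a linear relation among the switch conditions would orient $\tau$, which a trigon forbids. So $\dim W_\chi=6g-6$, and $W_\chi$ varies continuously with $\chi$.

A positive weight defines foliated bands, glued by affine maps, with a \emph{separatrix} issuing from each cusp. A \emph{connection} is a train path $\omega$ that leaves a switch $p$ and enters a switch $q$ through their large half-branches. Suppose that the separatrix of $p$ follows $\omega$, and let $x$ be its distance from the left edge of the current band. Then:
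\begin{itemize}
\item initially, $x$ is the width of the left small branch at $p$;
\item on entering a switch through the right small branch, we add the width of the left one;
\item on leaving a switch through the right small branch, we subtract the width of the left one.
\end{itemize}
Let $X_\omega(w)$ be the final value of $x$ minus the width of the left small branch at $q$, transported to the frame of the first branch. This formula defines a linear form on all lists of real numbers indexed by the branches.

Let $\|\omega\|\ge1$ be the sum, over the branches of $\omega$, of the factors converting their frames to the first frame. It increases when $\omega$ is prolonged. The coefficients of the terms of $X_\omega$ have total absolute value at most $C\|\omega\|$.

For a weight $w$ of any signs, the \emph{itinerary} of $p$ is the path from $p$ that turns right at the end of a connection $\omega$ if $X_\omega(w)>0$, and left if $X_\omega(w)<0$. A weight is \emph{regular} if it is positive and the value $0$ never occurs. For a maximal lamination carried by $\tau$, the itinerary of $p$ is the path followed by the spike that enters the neighborhood of $\tau$ at $p$.

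The \emph{$n$-type} of a weight or a lamination records the first $n$ branches of each itinerary. The positive weights with a given $n$-type $t$ form a convex cone $C_\chi(t)$.

\begin{lemma}[cf.\ \cite{BS}]\label{lem:count}
The maximal laminations carried by $\tau$ have at most $(n+1)^C$ different $n$-types.
\end{lemma}

\begin{proof}
A type is a family of $m$ disjoint simple arcs starting at the cusps. It is determined by the number of strands over each branch and the positions of the terminal points among these strands.
\end{proof}

\subsection{Splitting}

A branch is \emph{large} if both of its halves are. We always split the large branch with the lowest numbered cusp. The left and right splits generate a rooted tree of tracks, which we call \emph{nodes}. A node with no large branch is \emph{terminal}. A regular weight, or a maximal lamination carried by $\tau$, selects a path in this tree: its \emph{splitting sequence}. Splitting preserves the weight space, the homotopy type of the track, and the holonomy.

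The \emph{sides} $l_p,r_p$ of a cusp are the widths of its two small half-branches, always measured in its original frame. In a split, two cusps $p,q$ pass each other and advance to the opposite ends of the large branch. They cut it into three strips with widths proportional to $s_1,s_2,s_3$. Up to a scale for each cusp, the sides change by
\begin{equation}\label{eq:split}
p:\ (s_1+s_2,\,s_3)\mapsto(s_2,\,s_3),\qquad q:\ (s_1,\,s_2+s_3)\mapsto(s_1,\,s_2).
\end{equation}
The half-branch of width $s_1+s_2$ becomes the large half-branch of $q$, and that of width $s_2+s_3$ becomes the large half-branch of $p$. The outer strips prolong the other two half-branches, and the middle strip replaces the split branch.

Each branch of a node $\sigma$ runs along a train path of $\tau$. Let $\Lambda(\sigma)$ be the total combinatorial length of these paths.

\begin{lemma}\label{lem:band}
A split of $\sigma$ between $p$ and $q$ is decided by the sign of $X_\omega$, where $\omega$ is an initial connection of the itinerary of $p$ that is determined by $\sigma$ and has length at most $\Lambda(\sigma)$. The new side of $p$ is $|X_\omega(w)|$. Every shorter initial connection $\omega'$ satisfies $|X_{\omega'}(w)|\ge\min(l_p,r_p)$, the sides being taken before the split.
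\end{lemma}

\begin{proof}
By induction using \eqref{eq:split}, the band in front of a cusp can be followed back to the original position of that cusp without meeting another cusp in its interior. For a large branch this holds at both ends. Its band therefore runs uncut in $\tau$ from $p$ to $q$. Take $\omega$ to be its path.
\end{proof}

\begin{lemma}\label{lem:terminal}
A terminal node carries only one maximal lamination, if any, and it is a spun triangulation. If the node has a positive weight, then transport is contracting along all spiraling ends, and the positive weights are exactly the positive masses on the isolated leaves.
\end{lemma}

\begin{proof}
Draw an arrow out of each switch along its large half-branch. The arrow enters the next switch through a small half-branch, so a train path following one arrow follows arrows forever and ends in a cycle. The remaining $m/2=6g-6$ branches are small at both ends, and each lies on a single bi-infinite train path. Any other bi-infinite path is a cycle of arrows.

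For a positive weight, the width increases at every switch of a cycle when measured in a parallel frame. So transport around the cycle is contracting. The weights of the $6g-6$ small branches are then arbitrary, and they determine the others by geometric series.
\end{proof}

\section{Walls and linear coordinates}\label{sec:coord}

\subsection{A monotone direction}

The next lemma is a substitute for rotating the direction on a flat surface.

\begin{lemma}\label{lem:y}
There is $y\in W_\chi$ with $|y|\le C$ such that $X_\omega(y)\ge\|\omega\|$ for every connection $\omega$. In particular, the norm of $X_\omega$ on $W_\chi$ is comparable to $\|\omega\|$, and almost every positive weight is regular.
\end{lemma}

\begin{proof}
We seek positive elements $t_b,z_p$ of the line bundle, one for each branch and each cusp, such that
\[\sum_{b\subset E}t_b-z_p-z_q=0\]
for every side $E$ of a trigon, with endpoints $p,q$. By Stiemke's theorem of the alternative, a positive solution exists and the equations are independent, provided that no non-trivial combination of them has only non-negative coefficients.

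Let $f_E$ be the multipliers of such a combination. The coefficients of the $z_p$ show that a trigon with a positive side has two negative sides. The coefficients of the $t_b$ show that a negative side faces a positive side across each of its branches. By the second fact, the negative sides have total hyperbolic length at most that of the positive sides. By the first fact and the triangle inequality, there can then be no positive side, and hence no negative side. So a positive solution exists. Independence makes the choice locally uniform in $\chi$.

Traveling along $E$ from $p$ to $q$, use the coordinate $s$ that runs from $-z_p$ to $z_q$ and increases by $t_b$ along $b$. Set $y_b=s_{\rm right}-s_{\rm left}$. This does not depend on the direction of travel, and it satisfies the switch conditions.

Along a connection from $p$ to $q$, induction gives $x=z_p+\sum t_b-s_{\rm left}$, the sum being over the branches already traversed. The left small branch at $q$ has weight $-z_q-s_{\rm left}$. Hence
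\[X_\omega(y)=z_p+\sum_{b\subset\omega}t_b+z_q\ge c\|\omega\|,\]
and it remains to rescale $y$.
\end{proof}

Call a branch $b$ \emph{ordinary} if no component of $\tau\setminus b$ is orientable. In that case the switch conditions remain independent after setting $w_b=0$, so $w_b$ is a non-zero form on every $W_\chi$.

\begin{lemma}\label{lem:ordinary}
A branch that is not ordinary is large at a switch whose two small branches are ordinary.
\end{lemma}

\begin{proof}
Let $\tau'$ be an orientable component of $\tau\setminus b$. It contains the boundary of no trigon. There are at least four trigons, so $b$ separates $\tau$ and has the same trigon $P$ on both sides. A regular neighborhood of $\tau'$ then has a single boundary circle, and all cusps of $\tau'$ belong to $P$.

Since $\tau'$ is not a tree, this neighborhood has positive genus, and $\tau'$ has at least three switches. These account for all the cusps of $P$. So the cusp at the other end of $b$ belongs to a trigon $P'\ne P$, and $b$ is large there. The two small branches at that switch lie between $P$ and $P'$. They do not separate $\tau$, so they are ordinary.
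\end{proof}

Thus, for an $n$-type $t$, the cone $C_\chi(t)$ is cut out by $O(n+1)$ \emph{walls}: the kernels of the relevant $X_\omega$ and of the ordinary coordinates. A point of the cone at distance at least $\epsilon$ from these walls has all coordinates, and all these $|X_\omega|$, at least $c\epsilon$.

\subsection{From cocycles to weights}

Let $\cU$ be a small compact Hausdorff neighborhood, among maximal laminations, of the lamination defining $\tau$. Every $\lambda\in\cU$ is carried by $\tau$, and each of its complementary triangles contains exactly one trigon.

\begin{proposition}\label{prop:coord}
For each $\lambda\in\cU$ there are gains $\chi(\lambda)$ and a linear isomorphism $\Psi_\lambda:H_\rho\to W_{\chi(\lambda)}$ with the following properties.
\begin{enumerate}
\item If $\lambda(Z)\subset\lambda$, then $\Psi_\lambda(Z)$ lists the masses of the bending measure. In particular, it satisfies the non-strict inequalities of every type of $\lambda$.
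\item If $\lambda,\lambda'$ have the same $n$-type, then $\chi(\lambda)-\chi(\lambda')$ and $\Psi_\lambda-\Psi_{\lambda'}$ are $O(e^{-cn})$.
\item If a leaf of $\lambda$ follows a closed train path $\gamma$ of length $L$ for $2k$ consecutive turns, with $k\ge C$, then $\hol_{\chi(\lambda)}(\gamma)=\pm h_\rho(\gamma)+O(e^{(C-ck)L})$. The sign depends only on conventions.
\end{enumerate}
\end{proposition}

By item 2 and compactness, $\Psi_\lambda$ and its inverse are uniformly bounded.

\begin{proof}
Lift a tie to the universal cover, and let $P,Q$ be the triangles containing its ends. Every other triangle $R$ that it meets is a \emph{gap}, bounded by asymptotic leaves $R^-<R^+$. The \emph{depth} of a gap is the number of branches its spike has traversed. There are at most $m$ gaps of each depth. The gaps of depth at most $j$ divide the leaves into $O(j)$ packets of diameter $O(e^{-cj})$. Therefore, any function $F$ whose oscillation on these packets is $O(e^{-cj})$ satisfies
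\begin{equation}\label{eq:gap}
F(\ell')-F(\ell)=\sum_{\ell<R<\ell'}\bigl(F(R^+)-F(R^-)\bigr).
\end{equation}

Start with unit pole vectors $\hat v_\ell$ and the corresponding covectors $\hat e_\ell$. For a gap of depth $j$, the number $\hat e_{R^-}(\hat v_{R^+})$ is positive and equal to $1+O(e^{-cj})$. Put
\[v_\ell=\hat v_\ell\prod_{R<\ell}\hat e_{R^-}(\hat v_{R^+})^{-1},\qquad \delta_R=v_{R^+}-v_{R^-}.\]
Then $\delta_R$ lies on the line over the common endpoint of $R^\pm$. By \eqref{eq:gap}, this property determines the H\"older section $v_\ell$ up to scale. The dual sections $e_\ell$ therefore define a flat line bundle over $\tau$, which is the slithering bundle of \cite{BF}. Let $\chi(\lambda)$ be its gains.

For any cocycle $Z$ and triangle $R$, let $\alpha_R$ be the covector that agrees with $\phi_Z$ at the vertices of $R$. Write $v_P,v_Q$ for the poles of the first and last leaves, and define
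\begin{equation}\label{eq:beta}
\beta(P,Q)=\alpha_P(v_P)-\alpha_Q(v_Q)+\sum_R\alpha_R(\delta_R).
\end{equation}
The series converges exponentially, because $\alpha_R(\delta_R)=\phi_Z(\delta_R)$. The expression is additive when the tie is subdivided, unchanged when it is reversed, and zero for coboundaries. So it defines a linear map $\Psi_\lambda:H_\rho\to W_{\chi(\lambda)}$.

Suppose that $\lambda(Z)\subset\lambda$. Substituting $\alpha_R=\alpha_P-\int_{\ell<R}e_\ell\,d\mu$ and using \eqref{eq:gap} gives
\[\sum_R\alpha_R(\delta_R)=\alpha_P(v_Q-v_P)-\int e_\ell(v_Q-v_\ell)\,d\mu=\alpha_Q(v_Q)-\alpha_P(v_P)+\int d\mu.\]
Hence $\beta(P,Q)$ is the mass of the tie. Along an itinerary of $\lambda$, the number $X_\omega$ is then the signed mass between two triangles. This proves item 1.

Next suppose that $\Psi_\lambda(Z)=0$. Following a spike back to its cusp expresses $\beta(P,R)$ in terms of branch weights, so $\beta(P,R)=0$ for every gap. Let $\alpha_\ell$ be the covector that agrees with $\phi_Z$ at the endpoints of $\ell$ and takes the value $\alpha_P(v_P)+\sum_{R<\ell}\alpha_R(\delta_R)$ on $v_\ell$. Then \eqref{eq:gap} applies to $\ell\mapsto\alpha_\ell$, and $\alpha_{R^-}=\alpha_R=\alpha_{R^+}$. So $\alpha_P=\alpha_Q$. Any two triangles are joined by a chain of ties, so $\phi_Z$ is a single covector and $Z$ is a coboundary. By dimension, $\Psi_\lambda$ is an isomorphism.

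If $\lambda,\lambda'$ have the same $n$-type, their gaps of depth less than $n$ correspond in order, and the corresponding leaves are $O(e^{-cn})$-close. So are the vertices of their triangles $P$ and $Q$. The remaining gaps contribute $O(e^{-cn})$ to the product defining $v_\ell$ and to \eqref{eq:beta}. This proves item 2.

For item 3, lift the leaf to $\ell$. Then $\ell$, $\gamma\ell$ and the axis of $\gamma$ follow the same path for $(k-2)L$ branches on both sides of some tie. Their unit poles differ by $O(e^{-ckL})$, and a flat section has the same norm at $\ell$ and $\gamma\ell$ up to that relative error. The holonomy compares $\rho(\gamma)v_\ell$ with $v_{\gamma\ell}$. The pole of the axis is the middle eigenvector, and $\rho(\gamma)^{\pm1}$ has norm at most $e^{CL}$, so the estimate follows.
\end{proof}

\begin{corollary}\label{cor:compare}
Let $\lambda'\in\cU$, and let $t$ be an $N$-type with $n\le N\le e^{cn/2}$. The following holds for all $Z$ in the unit ball of $H_\rho$, outside a set of volume $O(N^2e^{-cn})$ depending only on $\lambda'$, $n$ and $t$. If $\lambda$ has the same $n$-type as $\lambda'$, and $\Psi_\lambda(Z)$ satisfies the non-strict inequalities of $t$, then $\Psi_{\lambda'}(Z)\in C_{\chi(\lambda')}(t)$.
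\end{corollary}

\begin{proof}
Passing from $\lambda$ to $\lambda'$ changes each relevant $X_\omega$ by $O(Ne^{-cn}\|\omega\|)$ and each coordinate by $O(e^{-cn})$. By Lemmas \ref{lem:y} and \ref{lem:ordinary}, it suffices to discard the $O(Ne^{-cn})$-neighborhoods of $O(N)$ walls.
\end{proof}

\section{A priori bounds}\label{sec:bounds}

In this section we show that a typical splitting sequence either terminates or is often balanced. No assumption is made on the holonomy.

We run the splitting sequence of a regular weight in continuous time. In the split \eqref{eq:split}, the side of $p$ that is cut shrinks at unit logarithmic speed, for time $\log(1+s_1/s_2)$. Then the side of $q$ does the same, for time $\log(1+s_3/s_2)$. These are the \emph{moves} of $p$ and $q$. The \emph{drop} $D$ of a move of $p$ is the resulting decrease of $\log\min(l_p,r_p)$.

Put $u_p=|\log(l_p/r_p)|$. It changes at unit speed while $p$ moves, and increases exactly while the narrower side shrinks. A weight is \emph{$R$-balanced} at a node if $u_p\le R$ for every $p$. With $u_p,u_q$ evaluated at the start of a split, we have:
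\begin{itemize}
\item[(F1)] The move of $p$ lasts at least $\log(1+e^{-u_q})$.
\item[(F2)] If the move of $p$ has positive drop, the split lasts at least $u_p$.
\end{itemize}
The first holds because $s_1/s_2\ge e^{-u_q}$. For the second, if the narrower side of $p$ is cut, then $q$ moves for time at least $\log(s_3/(s_1+s_2))=u_p$. If the wider side is cut, it takes time $u_p$ to become the narrower one.

By (F1), only finitely many splits begin before any given time.

\begin{definition}
A regular weight is \emph{$(A,T)$-tame} if its initial sides lie in $[e^{-A\sqrt T},A]$ and its moves, stopped at time $T$, satisfy
\[\sum(D-K)_+\le A\bigl(e^{-K/2}T+\sqrt T\bigr)\quad\text{for all integers }K\ge0.\]
\end{definition}

\subsection{Tame weights are often balanced}

\begin{proposition}\label{prop:bounds}
For each $A$ there are $R,c,T_0>0$ with the following property. Suppose that $T\ge T_0$, that $w$ is $(A,T)$-tame, and that its sequence does not terminate before time $T$. Then there are at least $cT$ nodes, reached before time $T$, at which $w$ is $R$-balanced and all sides are at most $e^{-cT}$.
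\end{proposition}

\begin{proof}
Let $U_R\subset[0,T]$ be the set of times at which the moving cusp has $u_p>R$.

If $u_p$ increases above level $R$ during a move, then that move has $D>0$, and either $D\ge R/2$ or the move starts with $u_p\ge R/2$. By (F2), its split lasts at least $R/2$. There are at most $4T/R+2$ such moves, so their total drop is at most
\[K(4T/R+2)+A\bigl(e^{-K/2}T+\sqrt T\bigr).\]
The time spent decreasing above $R$ exceeds the time spent increasing above $R$ by at most $\sum u_p(0)=O(\sqrt T)$. Taking $K=\lceil\sqrt R\rceil$ gives
\begin{equation}\label{eq:UR}
|U_R|/T\le\eta(R)+o(1)\text{ as }T\to\infty,\qquad \lim_{R\to\infty}\eta(R)=0,
\end{equation}
uniformly over tame weights.

An \emph{$L$-window} is an interval $[iL,(i+1)L]\subset[0,T]$. We always take $L\ge2$ and $0<\kappa\le1$. A cusp is \emph{$\kappa$-idle} in a window if it moves there for total time at most $\kappa$. A window is \emph{$(R,\kappa)$-calm} if it meets $U_{R-\kappa}$ in measure less than $\kappa$. We make three observations.
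\begin{itemize}
\item[(a)] Given $L$ and $\kappa$, the proportion of windows that are not calm is arbitrarily small when $R$, and then $T$, are large. This is \eqref{eq:UR}.
\item[(b)] If $u_p>R$ at some time in a calm window, then $p$ is $\kappa$-idle there. Indeed, $u_p$ cannot cross $[R-\kappa,R]$, so all the motion of $p$ lies in $U_{R-\kappa}$.
\item[(c)] A split meets at most $4R+2$ calm windows. Indeed, it spends time at most $4R$ outside $U_{R-\kappa}$, while a calm window spends time at least $1$ outside this set.
\end{itemize}

\begin{claim}
Let $1\le k\le m$ and $\delta>0$. There are $L,\kappa$ such that, for large $T$, at most a proportion $\delta$ of the $L$-windows have $k$ or more $\kappa$-idle cusps.
\end{claim}

\begin{proof}[Proof of the claim]
For $k=m$, take $L=m+1$ and $\kappa=1$. Proceeding downward, let $L,\kappa$ work for $k+1$ and $\delta$. Choose $R$ so that all but a proportion $\delta$ of the $L$-windows are $(R,\kappa)$-calm. Call an $L$-window \emph{bad} if it is not calm or has at least $k+1$ cusps that are $\kappa$-idle. The bad windows have proportion at most $2\delta$.

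Choose an integer $J>2\bigl(2R/\kappa+3(4R+2)\bigr)$. Choose $R'$ so that all but a proportion $\delta$ of the $JL$-windows are $(R',\kappa)$-calm. Finally, choose $\kappa'<\min\{\kappa,\log(1+e^{-R'})\}$.

Let $I$ be a calm $JL$-window with a set $\mathcal Q$ of $k$ cusps that are $\kappa'$-idle. We show that at least half of the $L$-windows in $I$ are bad. This is clear if another cusp is $\kappa$-idle in $I$. Otherwise, (b) gives $u_q\le R'$ throughout $I$ for all $q\notin\mathcal Q$. By (F1), no split contained in $I$ involves both a cusp in $\mathcal Q$ and a cusp outside it.

At the start of the first split contained in $I$, some branch $b$ joins $\mathcal Q$ to its complement, because the track is connected. During the splits contained in $I$, it continues to do so and is never split. By \eqref{eq:split}, its end outside $\mathcal Q$ passes through at most two phases, separated by one split.

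In the first phase, that end is a side of constant width of a fixed cusp $p\notin\mathcal Q$. Only the other side of $p$ shrinks, so $p$ moves for time at most $2R$ with $u_p\le R$. By (b), $p$ is $\kappa$-idle in all but $2R/\kappa$ of the calm $L$-windows in this phase. In the second phase, the end is the large half-branch of a cusp outside $\mathcal Q$, and that cusp does not move.

Apply (c) to the split between the phases and to the splits at the two ends of $I$. At most $2R/\kappa+3(4R+2)<J/2$ of the $L$-windows in $I$ fail to be bad, as asserted. So the $JL$-windows with $k$ or more $\kappa'$-idle cusps have proportion at most $5\delta+o(1)$. As $\delta$ was arbitrary, the claim follows.
\end{proof}

By the claim for $k=1$ and by (a), we can choose $L,\kappa,R$ so that four fifths of the windows are calm and have no idle cusp. By (b), all $u_p\le R$ throughout such a window. Each of them contains the start of a split, since more than two cusps move. Those in $[0,T/2]$ decrease every $\log(l_pr_p)$ by at least $cT$. Those in $[T/2,T]$ then provide the required nodes, after reducing $c$.
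\end{proof}

We also need a crude bound for combinatorial lengths.

\begin{lemma}\label{lem:length}
If $w$ is $(A,T)$-tame and $T$ is large, then all splits beginning before time $T$ are decided by the $\lceil e^{CT^2}\rceil$-type of $w$.
\end{lemma}

\begin{proof}
We have $u_p\le2T$, so (F1) bounds the number of these splits by $e^{3T}$. Group them into $O(T)$ runs, each of which is a single split or has total duration less than $1/10$.

Suppose that a branch is prolonged at $p$ during a run of the second kind. Just after that split, it is narrower than the other side of $p$ by a factor greater than $9$. For the rest of the run, this factor exceeds $8$. By (F2), this side cannot be cut during the run. It therefore remains small at $p$, and the branch is not split.

A middle strip inherits the length of the split branch. So every branch split during a run is no longer than the longest branch at the start of the run. Each run thus multiplies $\Lambda$ by at most $1+2e^{3T}$. Apply Lemma \ref{lem:band}.
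\end{proof}

\subsection{Most weights are tame}

Let $E_p(s,K)\subset W_\chi$ be the set of weights for which the first connection in the itinerary of $p$ with $|X_\omega|<s$ exists and satisfies $|X_\omega|<se^{-K}$.

\begin{lemma}\label{lem:jump}
For every convex set $M\subset B$, we have $\vol(M\cap E_p(s,K))\le Ce^{-K}(\vol M+s)$.
\end{lemma}

\begin{proof}
Fix a small constant $c$. We may assume that $e^{-K}\le c$. Consider a line parallel to the vector $y$ of Lemma \ref{lem:y}. For each connection $\omega$ witnessing that some point of this line is in $E_p(s,K)$, let $J_\omega$ be the interval of the line on which $|X_\omega|\le cs$. Its length is $O(s)$.

Every shorter initial connection $\omega'$ has $0<X_{\omega'}(y)\le CX_\omega(y)$. So $X_{\omega'}$ varies by less than $s/2$ on $J_\omega$ and keeps its sign. At every point of $J_\omega$, therefore, $\omega$ is the first connection of the itinerary with $|X_\omega|<s/2$. It follows that the intervals $J_\omega$ are disjoint.

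The part of $E_p(s,K)$ on the line lies in their union, and occupies at most a fraction $e^{-K}/c$ of each. It thus meets a segment of length $a$ in measure at most $Ce^{-K}(a+s)$. Integrate over the lines.
\end{proof}

For an $n$-type $t$, put $M=C_\chi(t)\cap B$. We allow $n=0$. Let $M'\subset M$ consist of the regular weights at distance at least $e^{-\sqrt T}$ from the walls of $C_\chi(t)$.

\begin{proposition}\label{prop:tame}
For each $\epsilon\in(0,1)$ there is $A$ such that, for large $T$, the $(A,T)$-tame weights of $M'$ fill $M$ up to volume $\epsilon\vol M+C(n+1)e^{-\sqrt T}$.
\end{proposition}

\begin{proof}
We have $\vol(M\setminus M')\le C(n+1)e^{-\sqrt T}$, and the condition on the initial sides holds on $M'$. Set
\[Y_K(w)=\sum_p\bigl|\{x\in[\sqrt T,2T]:w\in E_p(e^{-x},K)\}\bigr|.\]
By Lemma \ref{lem:band}, if a move takes $-\log\min(l_p,r_p)$ from at most $x$ to more than $x+K$, then $w\in E_p(e^{-x},K)$. Hence $\sum(D-K)_+\le Y_K+C\sqrt T$ on $M'$. By Lemma \ref{lem:jump} and Markov's inequality,
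\[\vol\{w\in M:Y_K>Ae^{-K/2}T\}\le (C/A)\,e^{-K/2}\bigl(\vol M+e^{-\sqrt T}\bigr).\]
Sum over $K$ and take $A$ large.
\end{proof}

Sides never increase. So Propositions \ref{prop:bounds} and \ref{prop:tame}, with $n=0$, $T\to\infty$ and then $\epsilon\to0$, give the following.

\begin{corollary}\label{cor:shrink}
For any gains, almost every positive weight either has a finite splitting sequence or has all sides tending to $0$.
\end{corollary}

\section{Holes in the splitting tree}\label{sec:holes}

We now show that each balanced node offers a definite chance of escape.

\subsection{Porous subtrees}

Let $\cN$ be a set of non-terminal nodes that is closed under passing to ancestors. Among the regular weights whose sequence passes through a node $\sigma$, let $\Bal_R(\sigma)$ consist of those that are $R$-balanced there. Let $H_k(\sigma)$ consist of those that leave $\cN$ within $k$ further splits.

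\begin{definition}
The set $\cN$ is \emph{porous} over a compact set $\cG$ of gains if, for every $R$, there are $k,c>0$ such that
\[\vol(H_k(\sigma)\cap B)\ge c\vol(\Bal_R(\sigma)\cap B)\quad\text{for all }\sigma\in\cN\text{ and }\chi\in\cG.\]
\end{definition}

\begin{proposition}\label{prop:escape}
Let $\cN$ be porous over $\cG$, let $\epsilon>0$, and let $T$ be sufficiently large. Take any $\chi\in\cG$, any $n$, and any $n$-type $t$, and put $M=C_\chi(t)\cap B$. Outside a set of volume
\[\epsilon\vol M+C(n+1)e^{-\sqrt T},\]
every $w\in M$ leaves $\cN$ by a sequence of splits decided by its $\lceil e^{CT^2}\rceil$-type.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:tame} with $\epsilon/2$. By Lemma \ref{lem:length}, it suffices to bound the volume of the set $E$ of tame weights in $M'$ that stay in $\cN$ until time $T$.

By Proposition \ref{prop:bounds}, each $w\in E$ lies in $\Bal_R(\sigma)$ for at least $cT$ nodes $\sigma\in\cN$ at which all sides are at most $e^{-cT}$. Since $w\in M'$, these sides are smaller than the initial sides and than all the $|X_\omega(w)|$ that define $t$. By Lemma \ref{lem:band}, such a node determines the $n$-type. So all weights passing through it lie in $C_\chi(t)$.

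Sum over the nodes of $\cN$ with this last property. A weight belongs to at most $k$ of the sets $H_k(\sigma)$, so
\[cT\vol E\le\sum_\sigma\vol(\Bal_R(\sigma)\cap B)\le C\sum_\sigma\vol(H_k(\sigma)\cap B)\le Ck\vol M.\]
The constants do not depend on $T$, $n$, $t$ or $\chi$.
\end{proof}

There are finitely many nodes up to orientation preserving homeomorphisms of $S$ that respect the numbering of the cusps. Choose a \emph{model} node in each class.

\begin{lemma}\label{lem:criterion}
Suppose that the following holds for every model $\sigma^*$ and all gains $\chi^*$ on it that admit a positive weight and have, up to order, the trigon holonomies of some member of $\cG$. There are finitely many finite splitting sequences from $\sigma^*$, each followed by a regular $\chi^*$-weight, such that whenever $f(\sigma^*)\in\cN$, the image under $f$ of at least one of them leaves $\cN$. Then $\cN$ is porous over $\cG$.
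\end{lemma}

\begin{proof}
Let $\sigma=f(\sigma^*)\in\cN$ have an $R$-balanced weight. Choose frames on $\sigma$ in which all coordinates of that weight equal $1$. The resulting gains lie in a compact set, depending only on $R$ and $\cG$, to which the hypothesis applies.

Following a given finite sequence is an open condition on gains and weights. By compactness, there are uniform $k,c$ such that the cone $H_k(\sigma)$ has volume at least $c$ in the unit cube of these coordinates.

On positive weights, the original norm is comparable to the sum of the $\tau$-coordinates. This is a linear form in the $\sigma$-coordinates with non-negative coefficients; let $a$ be their sum. All coordinates of an $R$-balanced weight are comparable, so $\Bal_R(\sigma)\cap B$ lies in the cube of side $C/a$. The positive weights in the cube of side $c/a$ lie in $B$. Linear changes of coordinates preserve ratios of volumes, and the lemma follows.
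\end{proof}

\subsection{Finding finite laminations}

\begin{proposition}\label{prop:finite}
Let $\sigma$ be a node with gains $\chi$ that admit a positive weight. If $\hol_\chi\ne0$, then some regular weight on $\sigma$ has a finite splitting sequence.
\end{proposition}

\begin{proof}
\textbf{Case: $\sigma$ is not recurrent.} Some branch $b$ lies on no closed train path, so each separatrix crosses it at most twice. Consider the strip in $b$ between an edge of the band and the nearest separatrix, or the whole band if there is none. It is never cut by a cusp. Following it along the boundary of the adjacent trigon, we find that it lies forever in one side of some cusp. That side does not tend to $0$. By Corollary \ref{cor:shrink}, almost every positive weight on $\sigma$ terminates.

\medskip\noindent
\textbf{Case: $\sigma$ is recurrent.} Say that a curve is \emph{fully carried} if it is carried and traverses every branch. The positive untwisted weights form an open set of measured laminations, so there is a fully carried simple closed curve $\gamma_0$. Its complement consists of the trigons and $6g-6$ channels between adjacent strands. Each channel joins two cusps.

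\begin{claim}
Some fully carried simple closed curve $\gamma$ has $\hol_\chi(\gamma)\ne0$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose not. Cut $\sigma$ open along the channels, leaving one left-turning diagonal across each. The resulting track is carried by $\sigma$ and is homotopy equivalent to it. It consists of $\gamma_0$ and $6g-6$ arcs. As we travel along $\gamma_0$, all ends of arcs on the right merge into it, and all ends on the left diverge from it. Since $\hol_\chi(\gamma_0)=0$, each oriented arc $a$ has a well-defined value $\hol_\chi(a)$.

An arc joining the two sides of $\gamma_0$ closes up to a fully carried simple curve by spiraling across $\gamma_0$. So its value is $0$. An arc $a$ with both ends on the left and an arc $a'$ with both ends on the right close up together, using two spiraling strands. An extra half twist exchanges the ends of $a'$. So $\hol_\chi(a)\pm\hol_\chi(a')=0$ for both signs, and both values vanish.

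It remains to see that if one of these last two kinds of arc occurs, then so does the other. Take the untwisted weight $y$ of Lemma \ref{lem:y}. Up to a common sign, the weight it induces on each diagonal is some $X_\omega(y)>0$. Adding the switch conditions along $\gamma_0$ shows that the two kinds have equal total weight, as required. Thus $\hol_\chi=0$, a contradiction.
\end{proof}

Choose an ideal triangulation of $S\setminus\gamma$, and spin all its ends in the direction of $\gamma$ in which transport contracts. The resulting spun triangulation is carried by $\sigma$. Indeed, $S\setminus\gamma$ retracts to the trivalent graph formed by its trigons and channels, and every reduced path in that graph follows a train path.

Positive masses on the isolated leaves sum, by geometric series, to a positive weight on $\sigma$. Any two triangles are separated by an isolated leaf, so this weight is regular and has the itineraries of the lamination. Each itinerary eventually follows $\gamma$ in the contracting direction. A leaf that does so for long enough does so forever, since there are finitely many leaves. Hence the sides of each cusp are cut only finitely often.
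\end{proof}

\begin{corollary}\label{cor:porous}
The set of all non-terminal nodes is porous over any compact set of gains each of which has non-trivial holonomy around some trigon.
\end{corollary}

\begin{proof}
Combine Lemma \ref{lem:criterion} and Proposition \ref{prop:finite}.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{maintrack}]
By Corollary \ref{cor:porous} and Proposition \ref{prop:escape} with $n=0$, almost every positive weight terminates. Apply Lemma \ref{lem:terminal}.
\end{proof}

\section{Trivial holonomy and the Fuchsian locus}\label{sec:rigid}

When all trigon holonomies vanish, the holes found above need not have definite size. We show that $\rho$ itself supplies other holes. Let $\cL_0\subset\cU$ consist of the laminations with an infinite splitting sequence and with trivial holonomy around every trigon. Let $\cN_0$ be the set of nodes in their sequences.

\begin{proposition}\label{prop:zero}
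If $\rho$ is not Fuchsian, then $\cN_0$ is porous over every compact set of gains.
\end{proposition}

\subsection{A characterization of Fuchsian representations}

An \emph{exponential polynomial} is a function $k\mapsto\sum c_ir_i^k$, where the sum is finite and $r_i>0$. If it vanishes at all large integers, then it is zero.

\begin{lemma}\label{lem:rigid}
Let $\rho$ be Hitchin. If $h_\rho(\partial Y)=0$ for every essential embedded pair of pants $Y$, then $\rho$ is Fuchsian.
\end{lemma}

\begin{proof}
\textbf{Step 1: $h_\rho$ vanishes on simple closed curves.} Let $c,d$ be disjoint simple closed curves with connected complement. Choose pants bounded by $c,a,a'$, where $a$ and $a'$ each cross $d$ once, in the same direction. Base the curves on $d$. Let $A,A',D$ be the images of $a,a',d$, written in a basis with $D=\operatorname{diag}(d_1,d_2,d_3)$ and $d_1>d_2>d_3$.

The axis of $d$ and its translate by $a$ have disjoint closures. By convexity, neither of these chords, nor a tangent at one of its ends, contains an endpoint or the pole of the other. So no entry of $A^{\pm1}$ vanishes. For a Fuchsian representation, $A$ is the symmetric square of a positive matrix. Since the Hitchin component is connected, all minors of $A$ are positive for a suitable choice of signs of the basis. Thus $AD^k$ has distinct positive eigenvalues for every real $k$. Expanding $\det A=1$ along the middle row also gives
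\begin{equation}\label{eq:TP}
A_{22}(A^{-1})_{22}>1.
\end{equation}

Twist the pants along $d$. By hypothesis, for every integer $k$ the middle eigenvalue of $A'D^k$ is $\nu$ times that of $AD^k$, where $\nu=e^{\pm h_\rho(c)}$. So $\det(x-AD^k)$ and $\det(x-\nu^{-1}A'D^k)$ have zero resultant over the Laurent polynomial ring generated by the functions $d_i^k$.

Suppose that $h_\rho(c)\ne0$. These monic cubics then have different constant terms, so the first is reducible and has a root in the ring. This root is a unit, hence of the form $br^k$. By continuity, it has the same rank among the eigenvalues for every real $k$. The top eigenvalue is comparable to $d_1^k$ at $+\infty$ and to $d_3^k$ at $-\infty$, and the reverse holds for the bottom one. So the root is the middle eigenvalue, and $r=d_2$. We obtain
\[b^3d_2^{3k}-b^2d_2^{2k}\sum_iA_{ii}d_i^k+b\,d_2^k\sum_i(A^{-1})_{ii}d_i^{-k}-1=0.\]
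If $d_2\ne1$, the coefficients of $d_2^{3k}$ and of $1$ give $b=A_{22}$ and $b(A^{-1})_{22}=1$. This contradicts \eqref{eq:TP}.

We have shown that $h_\rho(c)\ne0$ implies $h_\rho(d)=0$. The same applies to the pairs $(c,a)$ and $(c,a')$, and the hypothesis then gives $h_\rho(c)=0$ after all. So $h_\rho$ vanishes on non-separating curves. A separating curve bounds pants together with two non-separating ones, and Step 1 follows.

\medskip\noindent
\textbf{Step 2: an invariant quadratic form.} Now $\tr\rho(\gamma)=\tr\rho(\gamma)^{-1}$ for all simple $\gamma$. Let $a,b$ be simple loops crossing once, at the base point. A character of $\langle a,b\rangle$ in $\SL(3)$ is determined by the traces of $a^{\pm1}$, $b^{\pm1}$, $(ab)^{\pm1}$, $(ab^{-1})^{\pm1}$ and $[a,b]$ \cite{La}. These curves are all simple. Also, $\rho(a)$ and $\rho(b)$ have no common eigenvector or eigencovector. So $\rho|_{\langle a,b\rangle}$ is irreducible and self-dual. As the dimension is odd, it preserves a non-degenerate quadratic form $Q_{ab}$.

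Present $S$ as a $4g$-gon with opposite sides identified. The $2g$ loops through the center generate $\pi_1S$ and cross pairwise once. Take any three of them, $a,b,c$, and let $e_a,e_b,e_c$ be covectors vanishing on their axes. The forms invariant under $\rho(a)$ make up a plane containing $e_a^2$. So, after scaling,
\[Q_{ab}-Q_{ac}=xe_a^2,\qquad Q_{bc}-Q_{ab}=ye_b^2,\qquad Q_{ac}-tQ_{bc}=ze_c^2.\]
Adding gives $(1-t)Q_{bc}=xe_a^2+ye_b^2+ze_c^2$.

If $t\ne1$, the three covectors form a basis that diagonalizes $Q_{ab}$. The lines containing the axes of $b$ and $c$ then meet at the pole of the axis of $a$. This is impossible, since they cross inside $\Omega$. So $t=1$. The three squares are linearly independent, so $x=y=z=0$. Thus all the forms are proportional, and $\rho$ is Fuchsian.
\end{proof}

\subsection{An exponential lower bound}

\begin{lemma}\label{lem:loj}
Let $\rho$ be non-Fuchsian and let $\sigma^*$ be a recurrent node. There are a constant $C$ and pants $Y_1,\dots,Y_r$, all of whose boundary curves are fully carried by $\sigma^*$, such that
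\[\max_i|h_\rho(f(\partial Y_i))|\ge e^{-C\Lambda(\sigma)}\]
for every node $\sigma=f(\sigma^*)$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hitchin component of $\operatorname{Hom}(\pi_1S,\SL(3,\R))$. It is a closed semialgebraic set and an analytic manifold. The function $F_Y(\rho')=\exp h_{\rho'}(\partial Y)-1$ is analytic and semialgebraic on it, that is, Nash.

Suppose that $F_Y(\rho')=0$ for all pants with fully carried boundary curves, and let $Y$ be arbitrary. Choose a fully carried simple closed curve $\gamma$ crossing each component of $\partial Y$. High powers of the Dehn twist along $\gamma$ make those components fully carried. Interpolate the twists using real powers of $\rho'(\gamma)$. Then $F_Y$ becomes an analytic function of $k\in\R$ that is integral over the exponential polynomials and vanishes at all large integers. The constant term of a monic equation of least degree for it must be zero, so the function is zero. Hence $F_Y(\rho')=0$, and $\rho'$ is Fuchsian by Lemma \ref{lem:rigid}.

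The common zero set of any family of Nash functions is that of a finite subfamily \cite[\S\S8.6--8.7]{BCR}. This gives $Y_1,\dots,Y_r$ whose common zeros lie in the Fuchsian locus $\mathcal F$. The semialgebraic \L ojasiewicz inequality \cite[\S2.6]{BCR} then gives
\begin{equation}\label{eq:loj}
\operatorname{dist}(\rho',\mathcal F)^J\le C(1+|\rho'|)^C\max_i|F_{Y_i}(\rho')|\qquad(\rho'\in\mathcal H)
\end{equation}
for some $J$. Here we use matrix coordinates for the symmetric generating set $\mathcal S$ given by adjacency of the translates of a connected fundamental domain made of trigons of $\sigma^*$.

Apply this to $\rho'=\rho\circ f_*$, and write $\Lambda=\Lambda(\sigma)$. A lifted trigon of $\sigma$ is a trigon of $\tau$ together with three slits, so it has diameter $O(\Lambda)$. So does the image of the fundamental domain, which we take to contain the base point. Therefore $|\rho'|\le e^{C\Lambda}$.

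By Lemma \ref{lem:rigid}, there is $\delta\in\pi_1S$ with $\tr\rho(\delta)\ne\tr\rho(\delta)^{-1}$. A fixed loop representing $\delta$, crossing the neighborhood of $\tau$ along ties, meets $\sigma$ only $O(\Lambda)$ times. Reading off the fundamental domains that it visits gives
\[\delta=f_*(s_1\cdots s_j),\qquad s_i\in\mathcal S,\quad j=O(\Lambda),\]
where the image under $f_*$ of every subword has word length $O(\Lambda)$.

Expanding the product shows that moving $\rho'$ a distance $d$ changes $\rho'(s_1\cdots s_j)^{\pm1}$ by at most $e^{C\Lambda}\bigl((1+de^{C\Lambda})^j-1\bigr)$. At a Fuchsian representation, these two matrices have equal traces. So $\operatorname{dist}(\rho',\mathcal F)\ge e^{-C\Lambda}$, and \eqref{eq:loj} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
We verify the hypothesis of Lemma \ref{lem:criterion}. If $\hol_{\chi^*}\ne0$, use Proposition \ref{prop:finite}. Otherwise, the $\chi^*$-weights are untwisted weights and $\sigma^*$ is recurrent. Take the pants $Y_i$ of Lemma \ref{lem:loj} and a large integer $k$.

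For each $i$, choose a regular weight, typical for Corollary \ref{cor:shrink}, so close to the counting measure of $\partial Y_i$ that a strip of leaves follows each boundary curve for $2k$ turns. Its measured foliation has no saddle connection, so its separatrices are dense and enter these strips. The weight cannot terminate, by Lemma \ref{lem:terminal}, so its sides tend to $0$. By Lemma \ref{lem:band}, some finite part of its splitting sequence forces an itinerary to follow each boundary curve for $2k$ turns.

Suppose that $\sigma=f(\sigma^*)$ is a node and that some $\lambda\in\cL_0$ follows the image of this finite sequence. Since the trigon holonomies vanish, $\hol_{\chi(\lambda)}$ extends to a class in $H^1(S,\R)$. It therefore vanishes on $f(\partial Y_i)$. The components of this multicurve have lengths between $\Lambda(\sigma)$ and $C\Lambda(\sigma)$, so item 3 of Proposition \ref{prop:coord} gives
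\[|h_\rho(f(\partial Y_i))|\le Ce^{(C-ck)\Lambda(\sigma)}.\]
If $k$ is large enough, independently of $f$, then Lemma \ref{lem:loj} shows that this fails for some $i$. The corresponding sequence leaves $\cN_0$.
\end{proof}

\section{Typical bending data}\label{sec:proof}

\begin{proof}[Proof of Main Theorem \ref{main}]
Item 3 implies item 2. If $\rho$ is Fuchsian, then bending measures are ordinary measured laminations, and the purely atomic ones are weighted multicurves. These fill countably many cones of dimension at most $3g-3$. So item 2 implies item 1.

Suppose that $\rho$ is not Fuchsian. Every lamination is contained in a maximal one, and finitely many sets $\cU$ cover the compact space of maximal laminations. Fix one of them. For $j\ge1$, let $\cL_j\subset\cU$ consist of the laminations with an infinite splitting sequence and with $|\hol_{\chi(\lambda)}|\ge1/j$ around some trigon.

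\begin{claim}
For each $j\ge0$, the set of $Z$ such that $\lambda(Z)$ is contained in a member of $\cL_j$ is null.
\end{claim}

\begin{proof}[Proof of the claim]
By Corollary \ref{cor:porous} and Proposition \ref{prop:zero}, the sequences of the members of $\cL_j$ stay in a set $\cN$ that is porous over a compact set containing their gains. The set in the claim is a cone, so we may work in a small ball $B_0\subset H_\rho$ that every $\Psi_\lambda$ maps into $B$.

For each $n$-type $t$ occurring in $\cL_j$, choose $\lambda_t\in\cL_j$ of that type. Put
\[V_n=\sum_t\vol\{Z\in B_0:\Psi_{\lambda_t}(Z)\in C_{\chi(\lambda_t)}(t)\}.\]
For fixed gains, the cones of the $(n+1)$-types extending $t$ are disjoint subsets of the cone of $t$. So Corollary \ref{cor:compare} and Lemma \ref{lem:count} give $V_{n+1}\le V_n+n^Ce^{-cn}$ for large $n$. Hence $V_n$ is bounded.

Fix $\epsilon>0$, let $n$ be large, and set
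\[T=n^{1/4},\qquad N=\lceil\exp(n^{2/3})\rceil>e^{CT^2}.\]
Suppose that $\lambda(Z)\subset\lambda\in\cL_j$, and let $t$ be the $n$-type of $\lambda$. Apply Corollary \ref{cor:compare} to all $N$-types of members of $\cL_j$, using item 1 of Proposition \ref{prop:coord}. Unless $Z$ lies in a set of total volume at most $N^Ce^{-cn}$, the weight $\Psi_{\lambda_t}(Z)$ is positive and has the same $N$-type as $\lambda$.

Since $\lambda$ never leaves $\cN$, this weight lies in the exceptional set of Proposition \ref{prop:escape} for $\chi(\lambda_t)$ and $t$. The maps $\Psi_{\lambda_t}^{\pm1}$ are uniformly bounded. So the outer measure in $B_0$ of the set in the claim is at most
\[N^Ce^{-cn}+C\epsilon V_n+n^Ce^{-n^{1/8}}.\]
Let $n\to\infty$, and then $\epsilon\to0$.
\end{proof}

Thus, for almost every $Z$, the lamination $\lambda(Z)$ is contained in some $\lambda$, in one of our sets $\cU$, whose splitting sequence is finite. There are countably many such $\lambda$. After discarding countably many hyperplanes, we may therefore assume that $\Psi_\lambda(Z)$ lies on no wall. It is then regular, and it induces a positive weight on the terminal node.

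By Lemma \ref{lem:terminal} and Proposition \ref{prop:coord}, $\lambda$ is a $\rho$-contracting spun triangulation, and all its isolated leaves have positive mass. So $Z\in\Delta(\lambda)$.

Finally, integration is linear and injective on the orthant of masses, by Theorem \ref{thm:BF}. This orthant has dimension $6g-6$, so each $\Delta(\lambda)$ is open. Their union is open and has full measure, and is therefore dense.
\end{proof}

\end{document}
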